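\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbf H}
\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\J}{\mathcal J}
\newcommand{\V}{\mathcal V}
\newcommand{\Z}{\mathcal Z}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\SLE}{\operatorname{SLE}}
\newcommand{\dimH}{\dim_{\mathcal H}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\ep}{\epsilon}

\title{Almost sure two-sided mixed multifractal spectrum of SLE}
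\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the Hausdorff dimension of the set of points of an $\SLE_\kappa$ curve, $\kappa<8$, which have a prescribed harmonic exponent on the left, a prescribed harmonic exponent on the right, and a prescribed rate of spiraling. We also obtain the one-sided version for every $\kappa>0$. The answers are those predicted by Duplantier and by Duplantier and Binder. They hold almost surely for all values of the exponents at once, and the sets are non-empty exactly when the predicted dimension is non-negative. This extends the theorem of Gwynne, Miller, and Sun, which concerns one fixed exponent on one side without spiraling, and settles the case $\kappa=4$, $s=1$ which they left open. We deduce the almost sure rotation spectrum and the almost sure bulk integral means spectrum for complex powers.
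\end{abstract}

\tableofcontents

\section{Introduction}

The complement of a Schramm--Loewner evolution ($\SLE_\kappa$) is one of the few fractal domains for which the boundary behavior of the Riemann map can be described exactly. Near an exceptional boundary point, this map behaves like $\zeta\mapsto\zeta^{(1+i\lambda)/\alpha}$. The number $\alpha$ gives the rate of decay of the electrostatic potential, and $\lambda$ gives the rate at which the boundary spirals. A point which can be reached from both sides of the curve has two exponents $\alpha_-$ and $\alpha_+$. A multifractal spectrum records the Hausdorff dimension of the set of points with given exponents.

Duplantier predicted the spectrum of $\alpha$ in \cite{Dup00} and the two-sided spectrum of $(\alpha_-,\alpha_+)$ in \cite{Dup03}. Duplantier and Binder \cite{DB02} predicted the mixed spectrum of $(\alpha,\lambda)$; see \cite{Dup04,DB08} for versions with several sides. These derivations use quantum gravity or Coulomb gas methods and are not rigorous.

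Averaged integral means spectra were obtained rigorously in \cite{BS09,BDZ17}. For complex powers, averaged spectra are studied in \cite{DHNZ} and in work of Binder and Duplantier announced in \cite{GMS}. Almost sure spectra are known at the tip of the curve \cite{JVL12} and where the curve meets the boundary \cite{ABV16,Sch20}. In the bulk, Gwynne, Miller, and Sun \cite{GMS} proved the prediction of \cite{Dup00} almost surely for each fixed finite $\alpha$, using couplings with the Gaussian free field. For $\kappa=4$ the potential can decay faster than any power, and the extreme rate was found in \cite{KMS}. We know of no earlier almost sure result for the mixed or the two-sided spectrum.

Here we determine the joint spectrum of all three exponents. The proof works directly with the driving function and uses neither the free field nor reversibility.

\subsection{Mixed multifractal spectrum definition}

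Let $\eta$ be a chordal $\SLE_\kappa$ from $0$ to $\infty$ in the upper half-plane $\HH$, with hulls $(K_t)$. Let $f:\HH\to\HH\setminus K_1$ be the inverse of the centered Loewner map at time $1$. It extends continuously to $\ol\HH$ \cite{RS05,LSW04}. For a conformal map $\phi$ on $\HH$, put
\[
\ell_\phi(\zeta):=\log\im\zeta+\log\phi'(\zeta).
\]
For Loewner maps we always use the branch of $\log\phi'$ which vanishes at $\infty$.

Let $x\in\RR\setminus\{0\}$ with $f(x)\in\HH$, and write $r(y)=|f(x+iy)-f(x)|$. We say that $x$ has \emph{type} $(\alpha,\lambda)\in(0,\infty]\times\RR$ if
\begin{equation}\label{type}
\lim_{y\to0}\frac{\log y}{\log r(y)}=\alpha
\qquad\text{and}\qquad
\lim_{y\to0}\frac{\ell_f(x+iy)}{\log r(y)}=1+i\lambda .
\end{equation}
If only the second limit is required, we say that $x$ has \emph{rotation rate} $\lambda$. We have $\frac y2|f'(x+iy)|\le r(y)\le\int_0^y|f'(x+iu)|\,du$. So for $\alpha<\infty$, condition \eqref{type} is equivalent to
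\begin{equation}\label{stype}
\lim_{y\to0}\frac{\log f'(x+iy)}{-\log y}=s:=1-\frac{1+i\lambda}{\alpha}.
\end{equation}
The sets $\Theta^s$ of \cite{GMS} are defined by the real part of \eqref{stype}.

Let $\J=\{+\}$ (the \emph{one-sided case}) or $\J=\{-,+\}$ (the \emph{two-sided case}). We identify $\pm$ with $\pm1$. A \emph{parameter} is a vector $v=((\alpha_j)_{j\in\J},\lambda)\in(0,\infty]^\J\times\RR$, and it is \emph{finite} if every $\alpha_j$ is finite. Define
\[
\Theta(v):=\{z\in\HH:\text{for each $j\in\J$ there is $x_j$ of type $(\alpha_j,\lambda)$ with $jx_j>0$ and $f(x_j)=z$}\}.
\]
Let $\wt\Theta_j(v)\subset\RR$ be the set of points $x_j$ which arise in this way.

\subsection{Main results}

Set
\[
b:=\frac{(4+\kappa)^2}{8\kappa},\qquad
c:=\begin{cases}2+\kappa/2&\text{in the one-sided case,}\\ \kappa&\text{in the two-sided case,}\end{cases}
\]
and
\begin{equation}\label{F}
F(v):=b-\frac{c^2}{8\kappa}\Bigg(\frac1{1+\lambda^2}-\sum_{j\in\J}\frac1{2\alpha_j}\Bigg)^{-1}-\frac{(4-\kappa)^2}{16\kappa}\sum_{j\in\J}\alpha_j .
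\end{equation}
We put $F(v)=-\infty$ if the expression in large parentheses is not positive. For $\kappa=4$ the last term is zero, even if some $\alpha_j$ is infinite.

\begin{thm}\label{main}
Let $\kappa>0$ in the one-sided case and $\kappa\in(0,8)$ in the two-sided case. Almost surely, the following holds for all parameters $v$ simultaneously. If $F(v)<0$, then $\Theta(v)=\emptyset$. If $F(v)\ge0$, then $\Theta(v)\neq\emptyset$,
\[
\dimH\Theta(v)=F(v),\qquad\text{and}\qquad \dimH\wt\Theta_j(v)=F(v)/\alpha_j\quad\text{for each $j$ with $\alpha_j<\infty$.}
\]
For finite $v$ with $\lambda=0$, the same is true of the larger sets obtained by prescribing only the real part of \eqref{stype}.
\end{thm}

\begin{remark}
In the one-sided case, $F(\alpha,\lambda)=\alpha+b-b\alpha^2/(2\alpha-1-\lambda^2)$, which is \cite[Equation~(5)]{DB02}. In the two-sided case with $\kappa\in(4,8)$, the points of $\Theta(v)$ are cut points of the hull. The maximum of $F$ is then $3-3\kappa/8$, in agreement with the cut point dimension of \cite{MW17}. As in \cite{GMS}, exponents are defined through the conformal map. We do not treat the variant defined by the harmonic measure of Euclidean balls.
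\end{remark}

The theorem is new even in the setting of \cite{GMS}. There $\kappa\le4$, $D_\eta$ is the domain to the right of the whole curve, $\xi(s)=F(\frac1{1-s},0)$ is the one-sided spectrum, and $[s_-,s_+]=\{\xi\ge0\}$.

\begin{cor}\label{gmscor}
Let $\kappa\le4$. Almost surely, for every $s\in[s_-,s_+]$ the set $\Theta^s(D_\eta)\cap\eta((0,\infty))$ is non-empty and has dimension $\xi(s)$. In particular, $\dimH\Theta^1(D_\eta)=3/2$ for $\kappa=4$.
\end{cor}

The last assertion answers the question raised in \cite[Section~8.4]{GMS}. We also obtain the prediction \cite[Equation~(7)]{DB02}.

\begin{cor}\label{rotcor}
Let $\kappa>0$ and $\kappa_*=\min(\kappa,16/\kappa)$. Almost surely, for every $\lambda$ the set of points $f(x)$ such that $x>0$ has rotation rate $\lambda$ has dimension $1+\kappa_*/8-2\lambda^2/\kappa_*$ if this number is non-negative. The set is empty exactly when this number is negative.
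\end{cor}

\subsection{Integral means spectrum}

For $Q>1$ let $\mathcal K_Q=\{w:|w|\le Q,\ \im w\ge1/Q\}$. For $q\in\CC$, define the bulk integral means spectrum by
\[
\operatorname{IMS}(q):=\sup_{Q>1}\limsup_{y\to0}\frac1{-\log y}\log\int_{1/Q}^Q\big|e^{q\log f'(x+iy)}\big|\,\mathbf 1_{f(x+iy)\in\mathcal K_Q}\,dx .
\]
For complex $s$ with $|s|<1$, let
\[
\mathcal I(s):=\frac{b\,|s|^2(1-\re s)}{1-|s|^2}.
\]
With $s$ as in \eqref{stype}, the one-sided spectrum satisfies $F(\alpha,\lambda)/\alpha=1-\mathcal I(s)$.

\begin{cor}\label{imscor}
Let $\kappa>0$. Almost surely, for every $q\in\CC$,
\[
\operatorname{IMS}(q)=\sup\{\re(qs)-\mathcal I(s):|s|<1,\ \mathcal I(s)\le1\}.
\]
\end{cor}

For real $q$ this is the spectrum found in \cite{GMS}.

\subsection{Outline}

The proof rests on the following picture. Consider the piece of curve drawn during a short time interval. Its Euclidean size and its orientation are governed by the increments of the driving function \emph{before} the interval, through the reverse Loewner flow. Its harmonic measures from the two sides are governed by the increments \emph{after} the interval, through the forward flow of two real points. Along a nested sequence of intervals, all three exponents are therefore built from independent contributions.

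The reverse flow is the tool used for the tip spectrum in \cite{Law09,JVL12}, and the flow of a real point is the tool used for the boundary spectrum in \cite{ABV16}. Beffara \cite{Bef04} studied cut times through the future of the driving function. We combine the two directions of time to reach the bulk.

Section~\ref{prelim} collects the martingales and exponents. Section~\ref{onept} proves one-point estimates, and Section~\ref{upper} deduces the upper bounds. Section~\ref{single} defines the event used at one scale and estimates its probability. Section~\ref{twopt} proves a two-point estimate, which is short because the scales are exactly independent, and uses it to build one random tree of intervals that serves for all parameters. Section~\ref{lower} proves the lower bounds. Letting the tolerances shrink along the scales is an idea from \cite{GMS}. Letting the parameter vary along the scales, so as to treat all level sets at once, follows the work of Attia and Barral \cite{AB14} on branching random walks.

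\section{Preliminaries}\label{prelim}

\subsection{Basic notation}

Let $W=\sqrt\kappa B$ be the driving function. For $s\le t$, let $G_{s,t}$ be the centered Loewner map driven by the increments of $W$ on $[s,t]$, so that
\[
dG_{s,t}(w)=\frac{2\,dt}{G_{s,t}(w)}-dW_t,\qquad G_{s,s}(w)=w .
\]
Put $f_{s,t}=G_{s,t}^{-1}$ and $G_t=G_{0,t}$. Then $f=f_{0,1}$ and $f_{s,u}=f_{s,t}\circ f_{t,u}$. The \emph{reverse flow} is the solution of $d\wh G_t=-2\,dt/\wh G_t-dW_t$ with $\wh G_0(w)=w$. The map $f_{s,t}$ is the reverse flow at time $t-s$ driven by $u\mapsto W_{t-u}-W_t$. In particular it has the law of $\wh G_{t-s}$.

We use the hyperbolic metric $|d\zeta|/\im\zeta$ on $\HH$. If $\phi$ is conformal on $\HH$ and $\zeta,\zeta'$ are at hyperbolic distance $\Delta$, then the Koebe theorems give
\begin{gather}
|\log\phi'(\zeta)-\log\phi'(\zeta')|\le3\Delta,\qquad|\ell_\phi(\zeta)-\ell_\phi(\zeta')|\le4\Delta,\qquad|\phi(\zeta)-\phi(\zeta')|\le e^{5\Delta+\re\ell_\phi(\zeta)},\label{koebe}\\
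\tfrac12e^{\re\ell_\phi(\zeta)}\le\dist(\phi(\zeta),\partial\phi(\HH))\le2e^{\re\ell_\phi(\zeta)}.\label{quarter}
\end{gather}

For $w\in\HH$, up to the time at which $w$ is swallowed, write
\[
Z_t=G_t(w),\qquad Y_t=\im Z_t,\qquad\theta_t=\arg Z_t,\qquad\ell_t=\log Y_t-\log G_t'(w)=\ell_{f_{0,t}}(Z_t).
\]
The Loewner equation gives $d\log Y_t=-2|Z_t|^{-2}dt$ and $d\log G_t'(w)=-2Z_t^{-2}dt$. Hence
\begin{equation}\label{dl}
d\ell_t=(2\sin^2\theta_t+2i\sin\theta_t\cos\theta_t)\,d\log Y_t .
\end{equation}
In particular $Y_t$ and $\re\ell_t$ decrease. When there are several points $w_j$, we add a superscript $j$.

\subsection{SLE martingales}

Let
\[
h(\rho)=\frac{\rho(\rho+4-\kappa)}{4\kappa},\qquad k(\rho)=\frac{\rho(\rho+8-2\kappa)}{8\kappa},\qquad \wh k(\rho)=\frac{\rho(8+2\kappa-\rho)}{8\kappa}.
\]
In the one-sided case we set $\rho_-=0$ and omit all factors with exponent proportional to $\rho_-$. For real weights, the following martingales appear in \cite{SW05,Law09}.

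\begin{lem}
Let $\rho\in\CC$, let $\rho_j\in\RR$, let $w\in\HH$, and let $w_j\in\HH$ be distinct. The following are local martingales up to the first time a marked point is swallowed:
\begin{gather}
M_t^{\rho,w}:=Y_t^{h(\re\rho)}\exp\re\Big(\frac\rho\kappa\log Z_t-k(\rho)\ell_t\Big),\label{M1}\\
\big(|Z_t^+-Z_t^-|\,|Z_t^+-\ol{Z_t^-}|\big)^{\rho_-\rho_+/(4\kappa)}\prod_{j\in\J}M_t^{\rho_j,w_j},\label{M2}\\
\big(G_t(1)-G_t(-1)\big)^{\rho_-\rho_+/(2\kappa)}\prod_{j\in\J}G_t'(j)^{h(\rho_j)}|G_t(j)|^{\rho_j/\kappa},\label{M3}\\
\big(\im\wh G_t(w)\big)^{-|\rho|^2/(8\kappa)}\exp\re\Big(\frac\rho\kappa\log\wh G_t(w)+\wh k(\rho)\log\wh G_t'(w)\Big).\label{M4}
\end{gather}
Weighting by one of them adds to $W$ a drift $-\re(\rho/Z)\,dt$ for each marked point, where $\rho$ is the weight of the point and $Z$ is its current image.
\end{lem}

\begin{proof}
Up to an additive constant, the logarithm of each expression equals $-\frac1\kappa\int A\,dW-\frac1{2\kappa}\int A^2dt$ with $A=\sum\re(\rho/Z)$. For the forward flow this follows from the identities
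\begin{gather*}
-\frac{dW}Z=d\log Z+\Big(1-\frac\kappa4\Big)d\log G',\qquad
-4\Big(\re\frac\rho Z\Big)^2dt=\re(\rho^2\,d\log G')+|\rho|^2\,d\log Y,\\
d\log\big(|Z^+-Z^-|\,|Z^+-\ol{Z^-}|\big)=-4\re\frac1{Z^+}\re\frac1{Z^-}\,dt .
\end{gather*}
For a real point, replace $d\log Y$ by $d\log G'$. For the reverse flow, replace $1-\kappa/4$ by $1+\kappa/4$ and change the sign of one side of the second identity. The last assertion is Girsanov's theorem.
\end{proof}

\subsection{Properties of the exponents}

Given a finite parameter $v$ and real weights $(\rho_j)_{j\in\J}$, put
\begin{gather*}
\Lambda=1+\lambda^2,\qquad u_j=\rho_j+2-\frac\kappa2,\qquad S=4+\sum_j\rho_j=c+\sum_ju_j,\qquad\mu=S(1-i\lambda),\\
H=\frac{(S-4)(S+4-\kappa)}{4\kappa}=\sum_j\Big(h(\rho_j)+\frac{\rho_j}\kappa\Big)+\frac{\rho_-\rho_+}{2\kappa},\qquad
\Phi=b-\frac{S^2\Lambda}{8\kappa}+\sum_jh(\rho_j)\alpha_j .
\end{gather*}

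\begin{lem}\label{legendre}
For finite $v$, the infimum of $\Phi$ over all real weights is $F(v)$. If $F(v)>-\infty$, it is attained when
\begin{equation}\label{opt}
S=\frac c{1-\Lambda\sum_j1/(2\alpha_j)},\qquad u_j=\frac{S\Lambda}{2\alpha_j}>0 .
\end{equation}
\end{lem}

\begin{proof}
We have $h(\rho_j)=u_j^2/(4\kappa)-(4-\kappa)^2/(16\kappa)$. Let $A=\sum_j1/\alpha_j$. For fixed $S$, the minimum of $\sum_j\alpha_ju_j^2$ is $(S-c)^2/A$, attained when $u_j$ is proportional to $1/\alpha_j$. It remains to minimize $2(S-c)^2/A-\Lambda S^2$. If $\Lambda A\ge2$, this tends to $-\infty$ as $S\to\infty$. Otherwise its minimum is $-c^2/(1/\Lambda-A/2)$, attained at \eqref{opt}.
\end{proof}

Let $\V$ be the set of finite parameters with $F(v)>0$. For $v\in\V$, with the weights \eqref{opt}, define
\begin{equation}\label{nu}
\nu(v)=\frac{2S-\kappa}\mu,\qquad a_j(v)=\frac{S-\kappa/2}{u_j},\qquad d(v)=F(v)\re\nu(v).
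\end{equation}
Then
\begin{equation}\label{nurel}
\re\nu=\frac{2S-\kappa}{S\Lambda}>0,\qquad\nu=(1+i\lambda)\re\nu,\qquad a_j=\alpha_j\re\nu>1 .
\end{equation}
The functions $F$, $S$, $\nu$, and $d$ extend continuously to all parameters with $F\ge0$, finite or not, and $\re\nu>0$ there.

\begin{lem}\label{closure}
For $\kappa$ as in Theorem~\ref{main}, each parameter $v$ with $F(v)\ge0$ is a limit of points of $\V$.
\end{lem}

\begin{proof}
Suppose $\kappa\ne4$. Then $v$ is finite. By Lemma~\ref{legendre}, $F$ is an infimum of concave functions, so it is concave, and it suffices to show that $\V\neq\emptyset$. In the one-sided case, $F(1,0)=1$. In the two-sided case, take $\lambda=0$, $u_\pm=|2-\kappa/2|$, and $\alpha_\pm=S/(2u_\pm)$. Then \eqref{opt} holds and $h(\rho_\pm)=0$. So $F=b-S^2/(8\kappa)$, which is $1+\kappa/8$ for $\kappa<4$ and $3-3\kappa/8$ for $\kappa\in(4,8)$.

Suppose $\kappa=4$. If $F(v)=0$, we can make $F$ positive by slightly decreasing $|\lambda|$ or slightly increasing a finite $\alpha_j$. We then replace infinite entries by large finite ones.
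\end{proof}

\section{One point estimates for the forward maps}\label{onept}

In this section we bound the probability that given interior points witness a given type at distance $e^{-n}$. Fix a finite parameter $v$, a small $\delta>0$, and $Q>1$. Let $w_j\in\mathcal K_Q$ for $j\in\J$. In the two-sided case we assume that
\begin{equation}\label{sep}
e^{-(1+\delta)n}\le|w_+-w_-|\le e^{-(1-\delta)n}.
\end{equation}
Let $\mathcal E_n$ be the event that, for each $j\in\J$, we have $w_j\notin K_1$ and
\begin{equation}\label{En}
|\ell_1^j+(1+i\lambda)n|\le\delta n,\qquad|\log Y_1^j+\alpha_jn|\le\delta n,\qquad j\re Z_1^j\ge1/Q,\qquad|Z_1^j|\le Q .
\end{equation}

\begin{prop}\label{1pt}
Let $\gamma>F(v)$. If $\delta$ is small enough, depending on $\kappa$, $v$, and $\gamma$, then $\PP(\mathcal E_n)\le e^{-(2-\gamma)n}$ for all large $n$, uniformly in the points $w_j$. If $\lambda=0$, this remains true with $\re\ell_1^j$ in place of $\ell_1^j$ in \eqref{En}.
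\end{prop}

\begin{proof}
We use one martingale until the curve comes close to the points, and another one afterwards. By Lemma~\ref{legendre} we can fix real weights with $\Phi<\gamma$. The constants in $O(\cdot)$ terms containing $\delta$ depend only on $\kappa$, $v$, and these weights, and $n$ is large depending also on $\delta$ and $Q$. Let $\tau$ be the first time $t$ at which
\[
\re\ell_t^+\le-(1-3\delta)n\qquad\text{and}\qquad\sin^2\theta_t^+\ge\frac{\delta}{4(\alpha_++1)} .
\]

Suppose that $\mathcal E_n$ occurs. Then $\log Y^+$ decreases by at most $(\alpha_++1)n$ during $[0,1]$. Consider the time interval during which $\re\ell^+$ goes from $-(1-3\delta)n$ to $-(1-2\delta)n$. If the condition on $\theta^+$ failed throughout this interval, then by \eqref{dl} the decrease of $\log Y^+$ would be at least $2(\alpha_++1)n$. Hence $\tau<1$ and
\[
-(1-2\delta)n\le\re\ell_\tau^+\le-(1-3\delta)n .
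\]
So $\re\ell^+$ decreases by at most $4\delta n$ during $[\tau,1]$. By \eqref{dl} and the Cauchy--Schwarz inequality,
\[
|\im\ell_1^+-\im\ell_\tau^+|\le\big(2(\alpha_++1)n\big)^{1/2}(4\delta n)^{1/2}=O(\sqrt\delta\,n).
\]
In the two-sided case, \eqref{quarter} and \eqref{sep} show that the hyperbolic distance between $Z_\tau^-$ and $Z_\tau^+$ lies between constant multiples of $e^{-4\delta n}$ and $e^{-\delta n}$. Therefore $\ell_\tau^j=-(1+i\lambda)n+O(\sqrt\delta\,n)$ for each $j$. Moreover, each of $Y_\tau^j$, $|Z_\tau^j|$, $|Z_\tau^+-Z_\tau^-|$, and $|Z_\tau^+-\ol{Z_\tau^-}|$ equals $Y_\tau^+e^{O(\delta n)}$.

Let $M^1$ be \eqref{M1} with $w=w_+$ and $\rho=\kappa-4-\mu$, and let $M^2$ be \eqref{M2}. For this $\rho$,
\[
h(\re\rho)+\frac{\re\rho}\kappa=H,\qquad k(\rho)=\frac{\mu^2-(4-\kappa)^2}{8\kappa},\qquad\re\big(k(\rho)(1+i\lambda)\big)=\frac{S^2\Lambda}{8\kappa}+2-b .
\]
Thus on $\mathcal E_n$, up to errors of size $O(\sqrt\delta\,n)$,
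\begin{align*}
\log(M_\tau^1/M_0^1)&=H\log Y_\tau^++\big(S^2\Lambda/(8\kappa)+2-b\big)n,\\
\log M_\tau^2&=H\log Y_\tau^++n\textstyle\sum_jk(\rho_j),\\
\log M_1^2&=-n\textstyle\sum_jh(\rho_j)\alpha_j+n\sum_jk(\rho_j).
\end{align*}
The process $(M^1_{t\wedge\tau}/M^1_0)(M^2_t/M^2_{t\wedge\tau})$ is a positive local martingale started from $1$. On $\mathcal E_n$ the terms involving $Y_\tau^+$ cancel, and its value at time $1$ is $\exp((2-\Phi+O(\sqrt\delta))n)$. Fatou's lemma and Markov's inequality give the result. If $\lambda=0$ then $\rho$ is real, so $\im\ell$ plays no role.
\end{proof}

For infinite $\alpha$ we need an estimate with no condition on $Y_1$.

\begin{prop}\label{1pt4}
Let $\kappa=4$, $\lambda\in\RR$, and $\gamma>(3-\lambda^2)/2$. If $\delta$ is small enough, then for all large $n$ and all $w\in\mathcal K_Q$,
\[
\PP\big(w\notin K_1,\ |\ell_1+(1+i\lambda)n|\le\delta n\big)\le e^{-(2-\gamma)n}.
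\]
\end{prop}

\begin{proof}
Use $\sigma=-\re\ell_t$ as the time parameter. Since $\kappa=4$, we have $d\log Z=-dW/Z$, so $\theta$ becomes a standard Brownian motion. By \eqref{dl}, $d\im\ell=-\cot\theta\,d\sigma$. Let
\[
\mathcal L\psi=\tfrac12\psi''+\big(\tfrac12(1-\lambda^2)-\delta+\lambda\cot\theta\big)\psi,\qquad\psi_0=e^{-\lambda\theta}\sin\theta,\qquad\psi_1=1+\sqrt{\sin\theta}.
\]
Then $\mathcal L\psi_0=-\delta\psi_0$, and $\mathcal L\psi_1\sim-\frac18\sin^{-3/2}\theta$ is negative near $0$ and $\pi$. So $\psi=\psi_0+\ep\psi_1$ satisfies $\mathcal L\psi\le0$ on $(0,\pi)$ for small $\ep>0$. Consequently
\[
\psi(\theta)\exp\Big(\big(\tfrac12(1-\lambda^2)-\delta\big)\sigma-\lambda\im\ell\Big)
\]
is a positive supermartingale. Since $\psi\ge\ep$, on the event in question its value at $t=1$ is at least $\ep\exp((\Lambda/2-O(\delta))n)$. Now apply Markov's inequality.
\end{proof}

\section{Upper bounds for multifractal and integral means spectra}\label{upper}

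\subsection{Upper bound for the Hausdorff dimensions}

Let $v$ be finite. Consider a tuple $(x_j)_{j\in\J}$ with $jx_j>0$ and common image $f(x_j)=z\in\HH$. We call it \emph{$(v,\delta)$-approximate} if for infinitely many integers $n\ge1$ there are $y_j>0$ with
\begin{equation}\label{approx}
|f(x_j+iy_j)-z|=e^{-n},\qquad|\ell_f(x_j+iy_j)+(1+i\lambda)n|\le\frac{\delta n}2,\qquad|\log y_j+\alpha_jn|\le\frac{\delta n}2 .
\end{equation}

\begin{lem}\label{cover}
Let $\gamma>F(v)$. For each sufficiently small $\delta$, the following holds a.s. If $\gamma<0$, there are no $(v,\delta)$-approximate tuples. If $\gamma\ge0$, the corresponding points $z$ form a set of dimension at most $\gamma$, and the points $x_j$ form a set of dimension at most $\gamma/(\alpha_j-\delta)$.
\end{lem}

\begin{proof}
Fix an integer $Q$. There are $O(e^{(2+6\delta)n})$ tuples $(w_j)$ of points of $\mathcal K_Q\cap e^{-(1+\delta)n}\mathbf Z^2$ which satisfy \eqref{sep}. Apply Proposition~\ref{1pt} with some $\gamma'\in(F(v),\gamma)$, and take $6\delta<\gamma-\gamma'$. By Markov's inequality and the Borel--Cantelli lemma, a.s.\ for all large $n$ the event $\mathcal E_n$ occurs for at most $e^{\gamma n}$ of these tuples.

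Suppose that \eqref{approx} holds with $n$ large, and let $w_j$ be a lattice point nearest to $f(x_j+iy_j)$. By \eqref{quarter}, the hyperbolic distance from $Z_1^j=f^{-1}(w_j)$ to $x_j+iy_j$ is $o(1)$. In particular the $w_j$ are distinct. Hence \eqref{sep} and \eqref{En} hold, provided $Q$ is large enough in terms of $z$ and the $x_j$. Moreover $|w_j-z|\le2e^{-n}$ and $|Z_1^j-x_j|\le e^{-(\alpha_j-\delta)n}$.

So, for some $Q$ and infinitely many $n$, the point $z$ lies in one of at most $e^{\gamma n}$ balls of radius $2e^{-n}$. The same is true of $x_j$ with radius $e^{-(\alpha_j-\delta)n}$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of the upper bounds and emptiness in Theorem~\ref{main} and Corollary~\ref{rotcor}]
Fix rational numbers $\gamma$ and $\ep>0$. For each finite $v$ with $F(v)<\gamma$, choose $\delta(v)<\ep$ as in Lemma~\ref{cover}. There is an open neighborhood of $v$, of diameter less than $\ep$, such that each tuple whose type lies in it is $(v,\delta(v))$-approximate. Countably many of these neighborhoods cover the set of finite parameters with $F<\gamma$. Intersecting the corresponding almost sure events, over all $\gamma$ and $\ep$, proves the claims for all finite $v$ at once. The same argument on the slice $\{\lambda=0\}$, with $\re\ell$ in place of $\ell$, handles the last assertion of the theorem.

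Suppose $\kappa\ne4$. Then $f$ is a.s.\ H\"older continuous on bounded sets \cite[Theorem~5.2]{RS05}. So $\log y/\log r(y)$ stays bounded as $y\to0$, and infinite exponents do not occur. This ratio is also at least $1/4-o(1)$, by \eqref{koebe} and \eqref{quarter}. If $x$ has rotation rate $\lambda$, it follows that \eqref{type} holds along a subsequence of the scales $r(y)=e^{-n}$, for some $\alpha\in(0,\infty)$. Since \eqref{approx} is only required for infinitely many $n$, the countable cover above bounds the dimension in Corollary~\ref{rotcor} by $\max_\alpha F(\alpha,\lambda)$, and gives emptiness if this is negative. Finally, $F(\alpha,\lambda)=\Lambda F(\alpha/\Lambda,0)-b\lambda^2$, so for every $\kappa$,
\begin{equation}\label{maxF}
\max_{\alpha\in(0,\infty]}F(\alpha,\lambda)=\Lambda(1+\kappa_*/8)-b\lambda^2=1+\kappa_*/8-2\lambda^2/\kappa_* .
\end{equation}

Suppose $\kappa=4$. Repeat the one-sided argument with Proposition~\ref{1pt4} in place of Proposition~\ref{1pt}, omitting the last condition in \eqref{approx}. This gives the bound $(3-\lambda^2)/2$ in Corollary~\ref{rotcor} for all $\lambda$ at once, with emptiness when the bound is negative. This bound equals $F(v)$ if all the $\alpha_j$ are infinite. If exactly one of $\alpha_-$ and $\alpha_+$ is infinite, then $F(v)$ equals the one-sided spectrum at the finite exponent. The one-sided bounds then apply, on either side by reflection symmetry.
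\end{proof}

\subsection{Upper bound for the integral means spectrum}

\begin{proof}[Proof of the upper bound in Corollary~\ref{imscor}]
For $s\in\CC$ let
\[
\mathcal I^*(s)=\sup_{\rho\in\CC}\Big(\re(\wh k(\rho)s)-\frac{|\rho|^2}{8\kappa}\Big).
\]
This is a convex function. For $|s|<1$ the supremum is attained at $\rho=(4+\kappa)(\ol s-|s|^2)/(1-|s|^2)$ and equals $\mathcal I(s)$. Along each radius of the unit disk $\mathcal I$ tends to $\infty$, except along $[0,1)$, where it tends to $b/2\ge1$. Since $\mathcal I(0)=0$, convexity shows that $\{\mathcal I^*\le1\}\subset\{|s|<1\}\cup\{1\}$, and that the supremum in the corollary equals $\sup\{\re(qs)-\mathcal I^*(s):\mathcal I^*(s)\le1\}$.

The supermartingale property of \eqref{M4} gives, for $x\in[1/Q,Q]$ and $y\le1$,
\[
\EE\Big(\big|e^{\wh k(\rho)\log f'(x+iy)}\big|\,\mathbf 1_{f(x+iy)\in\mathcal K_Q}\Big)\le C(\rho,Q)\,y^{-|\rho|^2/(8\kappa)} .
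\]
Fix $\ep>0$. Consider the points $\zeta\in e^{-n}(\mathbf Z+i)$ with $\re\zeta\in[1/Q,Q]$ and $f(\zeta)\in\mathcal K_Q$. By Markov's inequality and the Borel--Cantelli lemma, each $s$ has a neighborhood $U$ of diameter less than $\ep$ with the following property. Almost surely, for large $n$, the number of these points with $n^{-1}\log f'(\zeta)\in U$ is zero if $\mathcal I^*(s)>1$, and is at most $e^{(1-\mathcal I^*(s)+\ep)n}$ otherwise.

By \eqref{koebe}, $|n^{-1}\log f'(\zeta)|\le4$ for large $n$, so finitely many such neighborhoods suffice. Also by \eqref{koebe}, for $y\in[e^{-n-1},e^{-n}]$ the integral defining $\operatorname{IMS}(q)$ is at most a constant times $e^{-n}\sum_\zeta|e^{q\log f'(\zeta)}|$. Here the sum is taken with $2Q$ in place of $Q$, and we use the continuity of $f$. Letting $\ep\to0$ proves the bound for all $q$ at once.
\end{proof}

\section{Event at a single scale}\label{single}

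In this section we define the event from which the lower bounds are built, and estimate its probability.

\subsection{Definitions and statement of the estimate}

The \emph{radius} of a time interval is the square root of its length. A \emph{step} is a pair of intervals $I=[s,t]\supset I'=[s',t']$. We denote their radii by $r$ and $r'$, and call $T=\log(r/r')$ the \emph{depth} of the step.

\begin{defn}\label{regular}
Let $v\in\V$, let $R,R'\ge2$, and let $E>0$. The step is \emph{$(v,R,R',E)$-regular} if the following hold.
\begin{enumerate}
\item The hyperbolic distance from $f_{s,s'}(ir')$ to $ir$ is at most $E$, and $|\log f_{s,s'}'(ir')-(1-\nu(v))T|\le E$.
\item For each $j\in\J$, each real $x$ with $jx\in[r'/R',r'R']$ is not swallowed by the flow $G_{t',\cdot}$ up to time $t$, and
\[
jG_{t',t}(x)\in[r/R,rR],\qquad|\log G_{t',t}'(x)+(a_j(v)-1)T|\le E .
\]
\end{enumerate}
\end{defn}

This event depends only on the increments of $W$ within $[s,s']$ and within $[t',t]$. By Brownian scaling, its probability is unchanged by an increasing affine change of time.

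Let $N$ be a multiple of $3$, and divide an interval into $N$ equal parts. Its \emph{children} are the $N/3$ parts which make up its middle third.

\begin{prop}\label{step}
Let $v\in\V$ and $\delta\in(0,1)$. There exist $N\ge6$ and $R\ge2$ such that, with
\[
T=\tfrac12\log N,\qquad m=e^{(1-\delta)d(v)T},\qquad p=3m/N,
\]
we have $m\ge2$, and the step from an interval to any given child is $(v,R,R,\delta T)$-regular with probability at least $p$.
\end{prop}

In the rest of this section the weights are given by \eqref{opt}. We use the ergodic theorem for one-dimensional diffusions \cite[Section~V.53]{RW}: for a recurrent diffusion with invariant probability $\pi$, the time average of a function in $L^1(\pi)$ converges a.s.\ to its $\pi$-mean, from any starting point.

\subsection{Reverse flow}

\begin{lem}\label{revlln}
Let $M$ be \eqref{M4} with $w=i$ and $\rho=4+\kappa-\mu$. Under the law weighted by $M$, a.s.\ as $L=\frac12\log t\to\infty$,
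\[
\log\im\wh G_t(i)\sim\log|\wh G_t(i)|\sim L,\qquad\log\wh G_t'(i)=(1-\nu+o(1))L,\qquad\log M_t=(e_1+o(1))L,
\]
where $e_1=(4+\kappa)/\kappa+S/8-b\re\nu$.
\end{lem}

\begin{proof}
Write $Z=\wh G_t(i)$ and $\theta=\arg Z$, and change time by $d\sigma=|Z|^{-2}dt$. Since $|Z|\ge1$, the weighted process exists for all $t$. We have $d\log Z=-(2+\kappa/2)Z^{-2}dt-dW/Z$, and $W$ has drift $-\re(\rho/Z)\,dt$. So in the time $\sigma$, the coefficients of $d\log|Z|$ are bounded functions of $\theta$. In particular $\sigma\to\infty$ as $t\to\infty$. For a Brownian motion $\wt B$,
\[
d\theta=S\sin\theta\,(\cos\theta-\lambda\sin\theta)\,d\sigma+\sqrt\kappa\sin\theta\,d\wt B_\sigma,\qquad\log\im Z=2\sigma,\qquad\log\wh G_t'(i)=2\int_0^\sigma e^{-2i\theta}.
\]

Put $g=2S/\kappa>1$. The scale density $e^{g\lambda\theta}\sin^{-g}\theta$ is not integrable at $0$ or at $\pi$, and the speed density $e^{-g\lambda\theta}\sin^{g-2}\theta$ is integrable. So $\theta$ is positive recurrent. Let $A$ be the stationary mean of $e^{-2i\theta}$. Integrating the derivative of $e^{-(g\lambda+i)\theta}\sin^{g-1}\theta$ over $(0,\pi)$ gives
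\[
(g-1)(1+A)=(1-ig\lambda)(1-A),\qquad\text{so}\qquad1-A=\frac{2(g-1)}{g(1-i\lambda)}=\nu .
\]
By the ergodic theorem, $\log\wh G_t'(i)=(2(1-\nu)+o(1))\sigma$, and $\sigma^{-1}\log|Z|$ converges. The limit is $2$, because $\theta=\pi/2$ at arbitrarily large times. Since $t=\int|Z|^2d\sigma$, we get $L\sim2\sigma$.

Finally, $\wh k(\rho)=b-\mu^2/(8\kappa)$ and $\re(\mu^2\nu)=S(2S-\kappa)$. Hence
\[
\frac{\log M_t}L\to\frac{\re\rho}\kappa+\re\big(\wh k(\rho)(1-\nu)\big)-\frac{|\rho|^2}{8\kappa}=e_1 .\qedhere
\]
\end{proof}

\subsection{Forward flow}

\begin{lem}\label{fwdlln}
Let $M$ be \eqref{M3}. Under the law weighted by $M$, the points $j\in\J$ are a.s.\ never swallowed, and as $L=\frac12\log t\to\infty$,
\[
\log|G_t(j)|\sim L,\qquad\log G_t'(j)=-(a_j-1+o(1))L,\qquad\log M_t=(e_2+o(1))L,
\]
where $e_2=H-\sum_jh(\rho_j)a_j$.
\end{lem}

\begin{proof}
Write $X_j=|G_t(j)|$, so that $\log G_t'(j)=-2\int X_j^{-2}dt$.

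In the one-sided case, change time by $d\sigma=X_+^{-2}dt$. Then $\log X_+$ is a Brownian motion with drift $u_+>0$. Hence $\log X_+\sim L\sim u_+\sigma$, while $\log G_t'(1)=-2\sigma$. This gives the first two claims, since $a_+-1=2/u_+$.

In the two-sided case, put $D=X_-+X_+$ and $\chi=X_+/D$, and change time by $d\sigma=D^{-2}dt$. It\^o's formula gives
\[
d\chi=\Big(\frac{2+\rho_+}\chi-\frac{2+\rho_-}{1-\chi}\Big)d\sigma+\sqrt\kappa\,d\wt B_\sigma,\qquad d\log D=\frac{2\,d\sigma}{\chi(1-\chi)} .
\]
Let $g_j=2(2+\rho_j)/\kappa=1+2u_j/\kappa>1$. The diffusion $\chi$ does not reach $0$ or $1$, and has invariant density proportional to $\chi^{g_+}(1-\chi)^{g_-}$. Since $t=\int D^2d\sigma\to\infty$, the points $\pm1$ are never swallowed. By the ergodic theorem, $\sigma^{-1}\log D$ has a finite positive limit, so $\log D\sim L$. In terms of the Beta function,
\[
\frac{-\log G_t'(1)}{\log D}=\frac{\int\chi^{-2}d\sigma}{\int\chi^{-1}(1-\chi)^{-1}d\sigma}\to\frac{\mathrm B(g_+-1,g_-+1)}{\mathrm B(g_+,g_-)}=\frac{2+\rho_-}{u_+}=a_+-1 .
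\]
Next, $\log X_+=-\frac12u_+\log G_t'(1)-\frac12\rho_-\log(D/2)$ plus a local martingale with quadratic variation $O(\sigma)$. Therefore $\log X_+/\log D\to\frac12(2+\rho_-)-\frac12\rho_-=1$. The other side is symmetric.

In both cases, the formula for $\log M_t$ follows from \eqref{M3} and the second expression for $H$.
\end{proof}

\subsection{Proof of Proposition~\ref{step}}

By \eqref{nurel} and Lemma~\ref{legendre},
\begin{equation}\label{sum}
e_1+e_2=2+\frac{S(2S-\kappa)}{8\kappa}-b\re\nu-\sum_jh(\rho_j)a_j=2-\Phi\re\nu=2-d(v).
\end{equation}
For a child, both $s'-s$ and $t-t'$ lie in $[r^2/3,2r^2/3]$. We let $N\to\infty$. All error terms below are uniform in the choice of child. The two conditions of Definition~\ref{regular} are independent, so we estimate them separately.

For the first condition, scale so that $r'=1$ and $r=e^T$. By Lemma~\ref{revlln}, with weighted probability tending to $1$ the condition holds with error $o(T)$ and $M_{s'-s}\le e^{(e_1+o(1))T}$. So its unweighted probability is at least $e^{-(e_1+o(1))T}$.

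For the second condition, fix a small $\ep\in(0,1/2)$ and let $R=e^{\ep T}$. Scale so that $r'=R$ and $r=Re^T$. We must follow the points with $jx\in[1,R^2]$ for a time $\tau$ with $\frac12\log\tau=(1+\ep)T+O(1)$. The target interval is $[e^T,e^{(1+2\ep)T}]$. Take $j=+$; the other side is the same.

By Lemma~\ref{fwdlln}, the following estimates hold with weighted probability tending to $1$. No point $x\in[1,R^2]$ is swallowed. Since $0\le G_u(x)-G_u(1)\le R^2$ for all $u$, we have $G_\tau(x)=e^{(1+\ep+o(1))T}$, which lies in the target interval. Furthermore,
\[
0\le\log\frac{G_\tau'(x)}{G_\tau'(1)}=\int_0^\tau\Big(\frac2{G_u(1)^2}-\frac2{G_u(x)^2}\Big)du\le\int_0^{R^6}\frac{2\,du}{G_u(1)^2}+\int_{R^6}^\infty\frac{4R^2\,du}{G_u(1)^3}.
\]
The first integral on the right is $(3(a_+-1)+o(1))\ep T$, and the second is $R^{-1+o(1)}$. So $\log G_\tau'(x)=-(a_+-1+O(\ep))T$, and the second condition holds if $\ep$ is small. Its unweighted probability is at least $e^{-((1+\ep)e_2+o(1))T}$.

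Take $\ep$ so small that also $\ep|e_2|<\delta d(v)$. By \eqref{sum}, the product of the two probabilities exceeds $p$ for large $N$. \qed

\section{Two point estimate}\label{twopt}

In this section we show that there are many long sequences of regular steps. We first do this for one parameter, and then for all parameters at once.

\subsection{Estimate for a single parameter}\label{block}

We need a step which enlarges the range of real points under control.

\begin{lem}\label{final}
Let $v\in\V$ and $R,C\ge2$. Let $I'$ be concentric with $I$, with $r'=r/C$. For large enough $E$, the step is $(v,R,C,E)$-regular with positive probability.
\end{lem}

\begin{proof}
If $W$ is constant on $[t',t]$ and $|x|\in[r/C^2,r]$, then $|G_{t',t}(x)|=(x^2+4(t-t'))^{1/2}\in[r\sqrt{3/2},r\sqrt3]$. By continuous dependence on the driving function, with positive probability none of these points is swallowed and $|G_{t',t}(x)|\in[r,2r]$ for all of them. On this event the other quantities in Definition~\ref{regular} are finite.
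\end{proof}

Fix $v,\delta,N,R,T,m,p$ as in Proposition~\ref{step}. Fix $C$ and $E$ as in Lemma~\ref{final}, and let $p_*>0$ be the probability in that lemma. For each child of $[0,1]$, choose a sub-event of the regularity event which has probability exactly $p$ and depends on the same increments. We say that the child is \emph{accepted} if this sub-event occurs. We transport this notion to all intervals by Brownian scaling.

Fix an integer $n$ and an interval $U$. Consider chains $U=U^0\supset U^1\supset\dots\supset U^n\supset U^*$. Here $U^i$ is a child of $U^{i-1}$, said to be of \emph{generation} $i$, and $U^n\supset U^*$ is the step of Lemma~\ref{final}. We call $U^*$ an \emph{offspring} of $U$ if $U^1,\dots,U^n$ are all accepted and the last step is $(v,R,C,E)$-regular. This event is independent of the increments of $W$ within $U^*$.

Let $\Z$ be the number of offspring, so that $\ol\Z:=\EE\Z=m^np_*$. Let $\Pi_i$ be the number of ordered pairs of offspring, equal or not, which lie in the same interval of generation $i$.

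\begin{prop}\label{2pt}
For $0\le i\le n$ we have $\EE\Pi_i\le(2p^{-2}+p_*^{-1})m^{-i}\ol\Z^2$. If $\ol\Z\ge1$, then $\PP(\Z\ge\ol\Z/2)\ge p^2/12$.
\end{prop}

\begin{proof}
Take two chains whose last common interval has generation $g<n$. Discard the two conditions at generation $g+1$. The remaining conditions depend on increments over disjoint time intervals, so they are independent. Hence both chains give offspring with probability at most $p^{g+2(n-g-1)}p_*^2$. There are at most $(N/3)^{g+2(n-g)}$ such pairs, so they contribute at most $p^{-2}m^{-g}\ol\Z^2$ in expectation. Summing over $g\ge i$ and adding the diagonal gives
\[
\EE\Pi_i\le2p^{-2}m^{-i}\ol\Z^2+\ol\Z .
\]
The first claim follows, since $\ol\Z=p_*^{-1}m^{-n}\ol\Z^2$. If $\ol\Z\ge1$, the case $i=0$ gives $\EE\Z^2\le3p^{-2}\ol\Z^2$. The Paley--Zygmund inequality gives the second claim.
\end{proof}

It will be important that the bound $p^2/12$ does not depend on $n$ or on $C$.

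\subsection{One tree for all parameters}\label{tree}

Fix $\ep_0\in(0,1)$ and non-empty finite sets $V_1\subset V_2\subset\cdots$ whose union is a dense subset of $\V$. The tree is built in stages $k=1,2,\dots$, and stage $k$ may use any $v\in V_k$. We choose the constants in three passes, so that no choice depends on a later one.

\medskip\noindent\emph{First pass.} Suppose that $\ep_{k-1}$ has been chosen. For each $v\in V_k$, take $N,R,T,m,p$ from Proposition~\ref{step} with $\delta=\delta_k:=1/(k+1)$. These depend on $(k,v)$. Choose $l_k$ so large that
\[
\sum_{v\in V_k}(1-p^2/12)^{l_k}\le\ep_{k-1}/4 .
\]
For $A\ge4$, define the \emph{trial intervals} $U_l=[1-A^{-l},1-A^{-l-1}]$ for $1\le l\le l_k$. We claim that $A$ and $C_k\ge2$ can be chosen so that
\begin{equation}\label{junction}
\PP\big([0,1]\supset U_l\text{ is $(v,C_k,R,C_k)$-regular for all $l\le l_k$ and $v\in V_k$}\big)\ge1-\ep_{k-1}/4 .
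\end{equation}
Indeed, a real point $x$ is not swallowed while the oscillation of $W$ is less than $|x|$. The time remaining after $U_l$ is $1/(A-1)$ times the length of $U_l$. So for large $A$, with probability close to $1$ none of the relevant points is swallowed. On that event the remaining conditions hold for some finite random constant, and we take $C_k$ large. Finally, put
\[
\ep_k=\frac{\ep_{k-1}}{16\,l_k\,\#V_k}.
\]

\noindent\emph{Second pass.} For each $k$ and $v\in V_k$, apply Lemma~\ref{final} with $C=C_{k+1}$ to get $E$ and $p_*$. By Proposition~\ref{2pt} and Markov's inequality, there is $B_k\ge1$, not depending on $n$, such that with probability at least $1-\ep_{k-1}/4$,
\begin{equation}\label{energy}
\Pi_i\le B_k(i+1)^2m^{-i}\ol\Z^2\qquad\text{for }0\le i\le n,
\end{equation}
for every trial interval and every $v\in V_k$.

\medskip\noindent\emph{Third pass.} Stage $k$ involves three kinds of steps: to a trial interval, to a child, and to an offspring. Let $\Gamma_k\ge1$ be an upper bound, over $v\in V_k$, for $C_k$, $C_{k+1}$, $R$, $E$, $B_k$, and $1/p_*$, and for $\max_ja_j(v)$ times the depth of any of these steps. Choose the number $n=n_k$ of generations at stage $k$ so that $\ol\Z\ge1$ for every $v\in V_k$ and
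\begin{equation}\label{nk}
n_k\ge k(\Gamma_1+\dots+\Gamma_{k+1}).
\end{equation}

We define the trial intervals of a general interval by an affine change of time.

\begin{prop}\label{good}
There is a notion of a \emph{$k$-good} interval such that $[0,1]$ is $1$-good with probability at least $1-\ep_0$, and the following holds. If $I$ is $k$-good and $v\in V_k$, then $I$ has a stage $k$ trial interval $U$ such that
\begin{enumerate}
\item the step $I\supset U$ is $(v,C_k,R,C_k)$-regular;
\item the offspring of $U$, defined with the constants for $(k,v)$, satisfy \eqref{energy};
\item at least $\ol\Z/4$ of these offspring are $(k+1)$-good.
\end{enumerate}
\end{prop}

\begin{proof}
Call every interval $(k,0)$-good. Call $I$ $(k,g+1)$-good if for each $v\in V_k$ it has a trial interval satisfying the three conditions, with ``$(k+1,g)$-good'' in the third. This property depends only on the increments within $I$, and it becomes more restrictive as $g$ increases.

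We show by induction on $g$ that, for all $k$, an interval fails to be $(k,g)$-good with probability at most $\ep_{k-1}$. If $I$ is not $(k,g+1)$-good, then one of the following occurs.
\begin{itemize}
\item The event in \eqref{junction} fails.
\item The bound \eqref{energy} fails for some $v$ and some trial interval.
\item For some $v$, every trial interval has $\Z<\ol\Z/2$.
\item For some $v$ and some trial interval, more than $\ol\Z/4$ offspring are not $(k+1,g)$-good.
\end{itemize}
The first two events each have probability at most $\ep_{k-1}/4$ by construction. So does the third, by Proposition~\ref{2pt}, the choice of $l_k$, and the independence of the trials. For the fourth, recall that being an offspring is independent of the increments within the offspring. So the expected number of offspring which are not $(k+1,g)$-good is at most $\ep_k\ol\Z$. The fourth event therefore has probability at most $4\ep_kl_k\#V_k=\ep_{k-1}/4$. This completes the induction.

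Now call $I$ $k$-good if it is $(k,g)$-good for every $g$. There are finitely many trial intervals and offspring, so the three conditions pass to the limit.
\end{proof}

\section{Lower bounds for multifractal and integral means spectra}\label{lower}

\subsection{Perfect points}

We first show that an infinite sequence of regular steps determines a point of $\Theta(v)$. The argument is deterministic. We work on the almost sure event that $f$ is continuous on $\ol\HH$ and that $W$ is H\"older continuous on $[0,1]$ of every order less than $1/2$.

\begin{lem}\label{perfect}
Let $[0,1]=I_0\supset I_1\supset\cdots$, where $I_n=[s_n,t_n]$ has radius $r_n=e^{-L_n}$. Suppose that the step $I_{n-1}\supset I_n$ has depth $T_n\ge\log2$ and is $(v_n,R_{n-1},R_n,E_n)$-regular. Suppose also that $v_n\in\V$ converges to a parameter $v$ with $F(v)\ge0$, and that
\begin{equation}\label{small}
E_1+\dots+E_n+\log R_n+T_n\max_ja_j(v_n)=o(L_n).
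\end{equation}
Then $z_n:=f_{0,s_n}(ir_n)$ converges to a point $z\in\Theta(v)$. With $\nu=\nu(v)$,
\begin{equation}\label{position}
z\in K_{t_n}\cup\RR\quad\text{for all $n$},\qquad\dist(z,K_{s_n}\cup\RR)\ge r_{n-1}^{\re\nu+o(1)} .
\end{equation}
\end{lem}

\begin{proof}
Note that \eqref{small} implies $L_{n+1}/L_n\to1$.

\emph{Step 1: the past.} Let $\beta_n=\ell_{f_{0,s_n}}(ir_n)$. We have $f_{0,s_n}=f_{0,s_{n-1}}\circ f_{s_{n-1},s_n}$. So the first regularity condition and \eqref{koebe} give $\beta_n-\beta_{n-1}=-\nu(v_n)T_n+O(E_n)$. Thus
\begin{equation}\label{beta}
\beta_n=-(\nu+o(1))L_n .
\end{equation}
By \eqref{koebe} again, $|z_{n+1}-z_n|\le r_n^{\re\nu+o(1)}$. Since $r_{n+1}\le r_n/2$, the limit $z$ exists and $|z-z_n|\le r_n^{\re\nu+o(1)}$. By \eqref{quarter}, $\dist(z_g,K_{s_g}\cup\RR)\to0$ as $g\to\infty$. As $K_{s_g}\subset K_{t_n}$, this proves the first part of \eqref{position}.

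Given $n$, let $g$ be the first index with $L_g\ge2L_n$. The domains $\HH\setminus K_s$ decrease, so the hyperbolic distance from $z_n$ to $z_g$ in $\HH\setminus K_{s_n}$ is at most $E_{n+1}+\dots+E_g=o(L_n)$. Hence $\dist(z_g,K_{s_n}\cup\RR)=r_n^{\re\nu+o(1)}$. Since $|z-z_g|\le r_n^{2\re\nu+o(1)}$, the second part of \eqref{position} follows. In particular $z\in\HH$.

\emph{Step 2: the future.} We treat $j=+$; the other side is the same. Let $A_n=\sum_{g\le n}a_+(v_g)T_g$. By \eqref{nurel}, $A_n\ge L_n$ and $A_n/L_n\to\alpha_+\re\nu\in[1,\infty]$. Iterating the second regularity condition shows that no $x\in[r_n/R_n,r_nR_n]$ is swallowed by $G_{t_n,\cdot}$ up to time $1$, and that
\begin{equation}\label{Gder}
\log G_{t_n,1}'(x)=L_n-A_n+o(L_n)
\end{equation}
uniformly for these $x$. The images $G_{t_n,1}([r_n/R_n,r_nR_n])$ are nested compact subintervals of $(0,\infty)$, of length $e^{-A_n+o(L_n)}$. Let $x_+$ be their common point.

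Put $\varrho_n=G_{t_n,1}(r_n)-G_{t_n,1}(r_n/2)=e^{-A_n+o(L_n)}$ and $\zeta_n=G_{t_n,1}(r_n)+i\varrho_n/100$. By Schwarz reflection, $f_{t_n,1}$ extends conformally to the disk of radius $\varrho_n$ centered at $G_{t_n,1}(r_n)$, and $\log f_{t_n,1}'$ is real at the center. The Koebe theorems in this disk give
\[
\Big|f_{t_n,1}(\zeta_n)-r_n-\frac{i\varrho_n}{100\,G_{t_n,1}'(r_n)}\Big|\le\frac{\varrho_n}{1000\,G_{t_n,1}'(r_n)},\qquad\ell_{f_{t_n,1}}(\zeta_n)=\log\im f_{t_n,1}(\zeta_n)+O(1).
\]
By \eqref{Gder}, $f_{t_n,1}(\zeta_n)$ is at hyperbolic distance $o(L_n)$ from $ir_n$. Also, $A_{n+1}-A_n=o(L_n)$ by \eqref{small}. So $\zeta_n$ is at hyperbolic distance $o(L_n)$ from $x_++iy$, for every $y\in[e^{-A_{n+1}},e^{-A_n}]$.

\emph{Step 3: the interval $I_n$.} The map $f_{s_n,t_n}$ is a reverse flow run for time $r_n^2$. The trajectory started from $ir_n$ has imaginary part at least $r_n$. Therefore
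\[
|\log f_{s_n,t_n}'(ir_n)|\le2,\qquad r_n\le\im f_{s_n,t_n}(ir_n)\le3r_n,\qquad|\re f_{s_n,t_n}(ir_n)|\le2r_n+|W_{t_n}-W_{s_n}| .
\]
The last bound is at most $r_ne^{o(L_n)}$. So $f_{s_n,t_n}(ir_n)$ is at hyperbolic distance $o(L_n)$ from $ir_n$, and $\ell_{f_{s_n,t_n}}(ir_n)=\log\im f_{s_n,t_n}(ir_n)+O(1)$.

\emph{Step 4: conclusion.} We have $f=f_{0,t_n}\circ f_{t_n,1}$ and $f_{0,t_n}=f_{0,s_n}\circ f_{s_n,t_n}$. The chain rule reads
\[
\ell_{\phi\circ\psi}(\zeta)=\ell_\phi(\psi(\zeta))+\ell_\psi(\zeta)-\log\im\psi(\zeta).
\]
Apply \eqref{koebe} in turn to $f_{0,s_n}$, $f_{0,t_n}$, and $f$, using the hyperbolic distances from Steps 2 and 3. For $y\in[e^{-A_{n+1}},e^{-A_n}]$ we get
\[
\ell_f(x_++iy)=\beta_n+o(L_n),\qquad|f(x_++iy)-z_n|\le r_n^{\re\nu+o(1)} .
\]
Hence $f(x_+)=z$. Together with \eqref{quarter}, this also gives $\log|f(x_++iy)-z|=-(\re\nu+o(1))L_n$. By \eqref{beta} and \eqref{nurel}, the two limits in \eqref{type} are $\alpha_+$ and $\nu/\re\nu=1+i\lambda$.
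\end{proof}

\subsection{Lower bound for the Hausdorff dimension of the subset of the curve}

\begin{prop}\label{lowerprop}
Almost surely, for every parameter $v$ with $F(v)\ge0$, the set $\Theta(v)$ is non-empty and $\dimH\Theta(v)\ge F(v)$.
\end{prop}

\begin{proof}
Since $\ep_0$ is arbitrary, it suffices to argue on the event that $[0,1]$ is $1$-good. This event does not involve $v$. Given $v$, use Lemma~\ref{closure} to choose $v^k\in V_k$ with $v^k\to v$. Write $T^k$ and $\ol\Z_k$ for the constants $T$ and $\ol\Z$ attached to $(k,v^k)$. Put $d=d(v)$ and $\nu=\nu(v)$.

For each $k$-good interval, fix a trial interval as in Proposition~\ref{good} for the parameter $v^k$. Start from $[0,1]$. At stage $k$, pass from the current $k$-good interval to a uniformly chosen $(k+1)$-good offspring of its trial interval. Listing all the intermediate intervals gives a nested sequence $(I_n)$, which we call a \emph{branch}. Let $\mathfrak m$ be the law of the branch, with $W$ held fixed.

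Every step of a branch is regular and has depth at least $\log2$, and the constants $R$ and $R'$ of consecutive steps match. By \eqref{nk}, during stage $k$ we have
\begin{equation}\label{Gammasmall}
\Gamma_1+\dots+\Gamma_k=O(L_n/k).
\end{equation}
A step to a child at stage $k$ has error $\delta_k$ times its depth. The other two steps of that stage have errors at most $\Gamma_k$. So \eqref{small} holds, and by Lemma~\ref{perfect} each branch determines a point $z\in\Theta(v)$. This finishes the proof if $F(v)=0$. From now on we assume $d>0$.

Let $I$ be an interval at which stage $k$ starts, with radius $r(I)$. Let $\mathfrak m(I)$ be the probability that the branch passes through $I$. Then $\mathfrak m(I)\le\prod_{g<k}4/\ol\Z_g$, and
\[
\log\ol\Z_g=(1-\delta_g)d(v^g)n_gT^g+O(\Gamma_g),\qquad-\log r(I)=\sum_{g<k}\big(n_gT^g+O(\Gamma_g)\big).
\]
Consequently
\begin{equation}\label{mass}
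\mathfrak m(I)\le r(I)^{d+o(1)}\qquad\text{as $k\to\infty$, uniformly in $I$.}
\end{equation}

Take two independent branches. By \eqref{mass} they are a.s.\ distinct. Let $\varrho$ be the radius of their last common interval. This interval has some generation $i<n_k$ within the trial interval of an interval $I$ as above. By \eqref{energy}, given values of $I$ and $i$ occur with probability at most
\[
16B_k\,\mathfrak m(I)^2(i+1)^2e^{-(1-\delta_k)d(v^k)iT^k},
\]
and in that case $\varrho\ge r(I)e^{-\Gamma_k-iT^k}$. Fix $\gamma\in(0,d)$. For large $k$, the number $(1-\delta_k)d(v^k)-\gamma$ is bounded below by a positive constant. Summing over $i$, we see that the contribution of stage $k$ to the mean of $\varrho^{-\gamma}$ is at most a constant times
\[
\sum_IB_ke^{\gamma\Gamma_k}\mathfrak m(I)^2r(I)^{-\gamma}\le\max_Ir(I)^{d-\gamma+o(1)} .
\]
Here we used \eqref{Gammasmall}, \eqref{mass}, and $\sum_I\mathfrak m(I)=1$. Since $r(I)\le2^{1-k}$, the right side is summable in $k$. Thus $\varrho^{-\gamma}$ has finite mean.

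Fix $\gamma'>\re\nu$. By \eqref{position}, there are $\ep>0$ and a Borel set $\mathcal A$ of branches with $\mathfrak m(\mathcal A)>0$ on which $\dist(z,K_{s_n}\cup\RR)\ge\ep r_{n-1}^{\gamma'}$ for all $n\ge1$. Suppose that two branches in $\mathcal A$ first differ at index $n$, with $I_n'$ to the left of $I_n$. Then $z'\in K_{t_n'}\cup\RR\subset K_{s_n}\cup\RR$, so $|z-z'|\ge\ep\varrho^{\gamma'}$.

The image of $\mathfrak m|_{\mathcal A}$ is therefore a non-zero measure carried by $\Theta(v)$ with finite $(\gamma/\gamma')$-energy. By Frostman's criterion, $\dimH\Theta(v)\ge\gamma/\gamma'$. Let $\gamma\to d$ and $\gamma'\to\re\nu$, and recall that $d=F(v)\re\nu$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

By Section~\ref{upper} and Proposition~\ref{lowerprop}, only the lower bound for $\wt\Theta_j(v)$ remains. Let $0<\gamma<1/\alpha_j$. The set $\wt\Theta_j(v)$ is a countable union of sets on each of which $y|f'(x+iy)|\le Cy^\gamma$ for all $y\le1$ and some fixed $C$. Take two points $x,x'$ of such a set with $y:=|x-x'|\le1$. Integrating $f'$ along the polygonal path $x,\ x+iy,\ x'+iy,\ x'$ and using \eqref{koebe} gives $|f(x)-f(x')|\le C'|x-x'|^\gamma$. Hence $\dimH\wt\Theta_j(v)\ge\gamma\dimH\Theta(v)=\gamma F(v)$. Let $\gamma\to1/\alpha_j$. \qed

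\begin{proof}[Proof of Corollaries~\ref{gmscor} and~\ref{rotcor}]
The lower bound and non-emptiness in Corollary~\ref{rotcor} follow from Theorem~\ref{main} at the maximizer in \eqref{maxF}.

For Corollary~\ref{gmscor}, scaling shows that the theorem holds with $f_{0,t}$ in place of $f$, for all integers $t\ge1$. Let $\phi$ be a conformal map from the unit disk onto $D_\eta$. For $\kappa\le4$ the curve is simple and transient, and it avoids $\RR\setminus\{0\}$ \cite{RS05}. So $\phi^{-1}\circ f_{0,t}$ extends conformally across $(0,\infty)$ by reflection. By \eqref{koebe}, the exponent of $|\phi'|$ at a point of $\eta((0,t))$ equals that of $|f_{0,t}'|$ at the positive preimage of the point. Taking the union over $t$ proves the claim for $s<1$.

If $\kappa=4$, a point of type $(\infty,0)$ satisfies $\ell_f(x+iy)/\log y\to0$, so it has $s=1$. This gives the lower bound $F(\infty,0)=3/2$. The upper bound is the dimension of the curve \cite{RS05,Bef08}.
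\end{proof}

\subsection{Lower bound for the integral means spectrum}

\begin{proof}[Proof of the lower bound in Corollary~\ref{imscor}]
We work on the event of Theorem~\ref{main}. Let $|s|<1$ with $\mathcal I(s)\le1$, and let $\ep>0$. The set of $x>0$ with $f(x)\in\HH$ which satisfy \eqref{stype} is non-empty and has dimension $1-\mathcal I(s)$. By countable stability, for some $Q$ it has a non-empty subset $X\subset[2/Q,Q/2]$ of dimension at least $1-\mathcal I(s)-\ep$, such that $f(X)\subset\mathcal K_{Q/2}$ and
\[
|\log f'(x+iy)+s\log y|\le\ep|\log y|\qquad\text{for $x\in X$ and $y\le1/Q$.}
\]
For all small $y$, the $y$-neighborhood of $X$ in $\RR$ has Lebesgue measure at least $y^{\mathcal I(s)+2\ep}$. On this neighborhood $f(x+iy)\in\mathcal K_Q$, and by \eqref{koebe} the integrand is at least a constant times $y^{-\re(qs)+|q|\ep}$. Hence $\operatorname{IMS}(q)\ge\re(qs)-\mathcal I(s)-(2+|q|)\ep$ for every $q$. Let $\ep\to0$.
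\end{proof}

\end{document}
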